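\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\title{A proof of the total insecurity conjecture\\ of Burns and Gutkin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\begin{document}

\maketitle

\begin{abstract}
\noindent A pair of points of a Riemannian manifold is secure if finitely many other points suffice to meet all the geodesics joining them. The manifold is totally insecure if it has no secure pair. We prove, as conjectured by Burns and Gutkin, that a $C^\infty$-generic metric on any closed manifold of dimension at least two is totally insecure.
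\end{abstract}

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\geq2$. Given a Riemannian metric, a pair $(x,y)$ of points, possibly equal, is \emph{secure} if some finite subset of $M\setminus\{x,y\}$ meets every nonconstant geodesic from $x$ to $y$. The metric is \emph{totally insecure} if no pair is secure.

In \cite[Section 5]{BuG}, Burns and Gutkin conjectured that most metrics are totally insecure. Total insecurity is known for metrics with positive entropy and no conjugate points \cite{BuG,LS}, for surfaces of genus at least two and generic two-tori \cite{BaG}, and for some analytic metrics on $S^2$ \cite{GL}. On an arbitrary manifold, Gerber and Ku \cite{GK} proved that a generic metric has a residual set of insecure pairs (see also \cite{HK}). Our purpose is to treat all pairs at once: we show that \emph{on every $M$, the totally insecure metrics form a residual subset of the space $\G$ of smooth metrics, with the $C^\infty$ topology}.

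The proof shares its broad outline with Monteil's insecure rational billiard \cite{Mo}. There, a sequence of trajectories winds for a long time in one cylinder, crosses a window, and winds in a second cylinder, and no third point lies on infinitely many of them. For us, the last property comes from transversality. The difficulty is to find the sequence. Serre's theorem gives infinitely many geodesics from $x$ to $y$, but they could all run along one closed geodesic, as on the round sphere. We show that, if this persists under perturbation, the closed geodesic is hyperbolic. Its two orientations then play the part of the cylinders, and a homoclinic or heteroclinic orbit plays the part of the window.

\section{The proof}

A \emph{ray} from $x$ to $y$ is a nonconstant geodesic segment joining them whose interior avoids $x$ and $y$. Rays are counted without orientation. We shall prove that, generically, a third point lies on at most $18$ rays from $x$ to $y$, and that there are infinitely many such rays.

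\subsection{Few rays through a point}

Let $F\subset M$ be finite. An \emph{edge} is an unoriented nonconstant geodesic segment with ends in $F$ and interior disjoint from $F$. A \emph{junction} is a tangent line at a point of $F$ whose two halves are the initial directions of two distinct edges.

\begin{lem}\label{junction}
For $g$ in a residual set $\G_0\subset\G$, every set $F$ of at most three points has at most $18$ junctions.
\end{lem}

\begin{proof}
A junction shares an edge with at most two other junctions. Among $19$ junctions we can therefore find $7$ with $14$ distinct edges. They give a solution of a system
\begin{equation}\label{system}
\exp_{p_i}(v_i)=p_i',\qquad \exp_{p_i}(-\tau_iv_i)=p_i''\qquad(1\leq i\leq7),
\end{equation}
where $p_i,p_i',p_i''\in F$, $v_i\in T_{p_i}M$ and $\tau_i>0$. There are finitely many ways to label the points. For each of them, we have $14n$ equations in at most $3n+7(n+1)<14n$ unknowns $(F,v_i,\tau_i)$.

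The $14$ edges have finitely many intersections and self-intersections. So each of them crosses a small ball that avoids $F$, the other edges and the rest of itself. Replace $g$ by $e^{2\varepsilon w}g$, with $w$ supported in this ball, and keep the initial vector of the edge. Its normal variation solves
$$J''+RJ=\nabla^\perp w,\qquad J(0)=J'(0)=0,$$
where $R$ is the curvature operator. The right side can be any normal field supported in a short subarc. Pairing it with the Jacobi fields that vanish at the far end shows that the final value of $J$ is arbitrary. Tangential displacements of the ends are obtained by rescaling $v_i$ and $\tau_i$.

Hence there is a finite dimensional space $W$ of functions $w$ such that (\ref{system}) has surjective differential with respect to $w$ and the unknowns. This remains true for metrics near $g$ and unknowns in a compact neighbourhood $Q$ of our solution. For such a metric, the solutions with $w$ small lie in a manifold of dimension less than $\dim W$, whose projection to $W$ has empty interior. So, near $g$, the metrics that admit a solution in $Q$ form a closed nowhere dense set. Since $\G$ is second countable, countably many of these neighbourhoods cover all the solutions with $14$ distinct edges.
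\end{proof}

Let $g\in\G_0$ and $z\notin\{x,y\}$. A ray from $x$ to $y$ that passes through $z$ gives a junction of $\{x,y,z\}$ at $z$, and this junction determines the ray. So $z$ lies on at most $18$ rays.

\subsection{Pairs with finitely many rays}

Suppose that $g\in\G_0$ and that there are only finitely many rays from $x$ to $y$. Every nonconstant geodesic from $x$ to $y$ contains a ray, so it lies on one of finitely many complete geodesics. By Lemma \ref{junction}, those that are not closed meet $\{x,y\}$ finitely many times. Hence, for some integer $T$:

\begin{quote}
$(*)$\quad finitely many geodesics from $x$ to $y$ have length at most $T$, and all the others run along prime closed geodesics of length less than $T$, which are finite in number.
\end{quote}

Let $\E_T$ be the set of metrics having a pair that satisfies $(*)$. It remains to prove that $\E_T$ is nowhere dense.

Closed geodesics will have unit speed. If $c$ has length $L$, $c(t_x)=x$ and $c(t_y)=y$, we denote by $\sigma_m$ $(m\in\Z)$ the segment of $c$ from time $t_x$ to time $t_y+mL$. The long geodesics in $(*)$ fall into finitely many such \emph{families} $(\sigma_m)$.

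\medskip
\noindent\emph{First case: $\pi_1(M)$ is infinite.} Then $\E_T$ is empty. Indeed, every homotopy class of paths contains a geodesic, so $(*)$ makes $\pi_1(M)$ a finite union of cosets of cyclic subgroups. By B.~H.~Neumann's lemma, it is virtually $\Z$. A closed manifold of dimension $n\geq 2$ is not homotopy equivalent to a circle, so the universal cover $\widetilde M$ is not contractible. By Serre's theorem \cite{Se}, any two distinct points of $\widetilde M$ are then joined by infinitely many geodesics. But a family either meets each homotopy class at most once or stays in finitely many classes. So all but finitely many classes contain finitely many geodesics, a contradiction.

\medskip
\noindent\emph{Second case: $\pi_1(M)$ is finite.} This occupies the rest of the proof. We first recall some Morse theory \cite{GM,Ch}. Homology has coefficients in $\Z/2$.

Let $\Omega$ be a component of the space of $H^1$ paths $[0,1]\to M$ between two given points, and set
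$$\ell(\gamma)=\Big(1+\int_0^1|\dot\gamma|^2\Big)^{1/2},\qquad \Omega^a=\{\ell<a\}.$$
On a geodesic, $\ell$ differs from the length by at most $1$. Call an isolated geodesic \emph{visible} in degree $j$ if its local homology in degree $j$ is nonzero. This implies $\ind\leq j\leq\ind+n-1$, and nondegenerate geodesics are visible. When all geodesics are isolated, $H_j(\Omega^{a'},\Omega^a)=0$ unless some geodesic with $a\leq\ell<a'$ is visible in degree $j$.

Attaching fixed paths at both ends gives homotopy equivalences between any two of the spaces $\Omega$. These maps and the associated homotopies raise $\ell$ by at most a constant, which depends only on the diameter of $\widetilde M$.

By \cite{Se}, $H_j(\Omega)\neq0$ for infinitely many $j$. For these $j$, put
$$a_j=\inf\{a: H_j(\Omega^a)\to H_j(\Omega)\text{ is nonzero}\},\qquad \mu(g)=\liminf a_j/j .$$
The number $\mu(g)$ depends neither on the two points nor on the component, and
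\begin{equation}\label{lip}
e^{-\sup|w|}\mu(g)\leq\mu(e^{2w}g)\leq e^{\sup|w|}\mu(g).
\end{equation}

Finally, let $c$ be a closed geodesic of length $L$. Its mean index $\alpha=\lim\ind(c^m)/m$ is the average over $|\zeta|=1$ of the index of the second variation on complex normal fields with $\xi(t+L)=\zeta\xi(t)$ \cite{Bo}. It varies continuously with $(g,c)$, and every segment $\sigma$ running along $c$ satisfies
\begin{equation}\label{index}
\ind\sigma=\frac{\alpha}{L}\,\mathrm{length}(\sigma)+O(1),
\end{equation}
locally uniformly in $(g,c)$.

\medskip
Suppose from now on that $\E_T$ is dense in a nonempty open set $\U$. We shall shrink $\U$ several times. For a generic metric, all closed geodesics are nondegenerate \cite{A}, and if $n\geq3$ the prime ones are simple and pairwise disjoint \cite{R}. We take $\U$ to be a small neighbourhood of such a metric. For $g\in\U$, the prime closed geodesics of length less than $T$ then belong to a finite list $c_1(g),\dots,c_k(g)$, given by the implicit function theorem. They are simple and disjoint if $n\geq3$.

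Let $g\in\E_T\cap\U$, with its pair $(x,y)$. Each $a_j$ is the value of $\ell$ at a geodesic visible in degree $j$. Along a subsequence realizing $\mu(g)$, these geodesics belong to one family, on one of the $c_i$. By (\ref{index}), this $c_i$ satisfies $\alpha>0$ and $\mu=L/\alpha$. The same $i$ occurs for a somewhere dense set of metrics. So we may shrink $\U$, write $c=c_i$, and assume that there is a dense set $\D\subset\U$ such that:

\begin{quote}
each $g\in\D$ has a pair $(x,y)$ satisfying $(*)$, and a family $(\sigma_m)$ from $x$ to $y$ along $c$ with infinitely many visible members.
\end{quote}

By continuity,
\begin{equation}\label{resonance}
\alpha(g)\,\mu(g)=L(g)\qquad\text{for all }g\in\U .
\end{equation}

\subsection{The closed geodesic is hyperbolic}

The comparison of the mean index with the growth of minimax values is an idea of Hingston and Rademacher \cite{HR}.

\begin{lem}\label{hyperbolic}
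The geodesic $c$ is hyperbolic for every $g\in\U$.
\end{lem}

\begin{proof}
Take Fermi coordinates $(t,q)$ around a short arc of $c$ without multiple points. Let $\rho$ be supported near this arc and equal to $\kappa(t)|q|^2$ for small $q$, where $0\leq\kappa\leq1$ is a nonzero bump function. For $g_s=e^{2s\rho}g$, the curve $c$ is still a geodesic of length $L$. Its index forms are
$$H_{s,\zeta}(\xi)=H_{0,\zeta}(\xi)+2s\int\kappa|\xi|^2 .$$

Let $\rho_r$ be $\rho$ cut off to $|q|\leq r$, so that $0\leq\rho_r\leq r^2$. Fix a small $s$. For $s'$ close to $s$, the metrics $g_{s'}$ and $e^{2(s'-s)\rho_r}g_s$ lie in $\U$ and agree near $c$. By (\ref{resonance}) they have the same $\mu$, so (\ref{lip}) gives
$$|\log\mu(g_{s'})-\log\mu(g_s)|\leq r^2|s'-s|.$$
Since $r$ is arbitrary, $\mu(g_s)$ has zero derivative. Hence $\alpha(g_s)$ is constant for small $s$.

Suppose that the linearized Poincar\'e map of $c$ for $g$ has an eigenvalue $\zeta_0$ of modulus one, that is, $H_{0,\zeta_0}$ is degenerate. Null vectors are Jacobi fields, and a nonzero Jacobi field cannot vanish on the support of $\kappa$. So, for small $s>0$,
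$$\ind H_{-s,\zeta_0}\geq(\ind+\nul)H_{0,\zeta_0}>\ind H_{0,\zeta_0}\geq(\ind+\nul)H_{s,\zeta_0}.$$
By semicontinuity, $\ind H_{-s,\zeta}>\ind H_{s,\zeta}$ for $\zeta$ near $\zeta_0$. The weak inequality holds for all $\zeta$. Averaging gives $\alpha(g_{-s})>\alpha(g_s)$, a contradiction.
\end{proof}

We write $c^+$ and $c^-$ for the two orbits of the geodesic flow on the unit tangent bundle $SM$ that lie over $c$. Their stable and unstable manifolds have dimension $n$ and are Lagrangian. Reversal of velocities exchanges $W^s(c^\pm)$ and $W^u(c^\mp)$.

\subsection{The two ends}

The \emph{multiplicity} of a time $t$ for $c^+$ is the dimension of the space of stable normal Jacobi fields that vanish at $t$. We call $t$ \emph{regular} for $c^+$ if this number is zero, and \emph{singular} otherwise. Regularity means that the fibre $S_{c(t)}M$ is transverse to $W^s(c^+)$ at $\dot c(t)$. We make the same definitions for $c^-$. As for any Lagrangian family of Jacobi fields, singular times are isolated. The sum of their multiplicities over an interval with regular ends is a Maslov index, so it is locally constant in $g$.

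Given a time $t_0$, choose $t_1>t_0$ close to it, with no singular time in $(t_0,t_1]$. Near $\dot c(t_1)$, the local stable manifold is the graph of $-\nabla B$ for a smooth function $B$ vanishing at $c(t_1)$. On a small disc $D$ orthogonal to $c$ and centred at $c(t_1)$, consider
\begin{equation}\label{f}
f(q)=d(c(t_0),q)+B(q).
\end{equation}
The centre is a critical point of $f$, and its nullity is the multiplicity of $t_0$. We call $t_0$ a \emph{fold} if, for some such choice, the nullity is one and the third derivative of $f$ along the kernel is nonzero.

\begin{lem}\label{fold}
After shrinking $\U$, all singular times of $c^+$ and $c^-$ are folds.
\end{lem}

\begin{proof}
We treat $c^+$; the argument is then repeated for $c^-$. We first show that $B|_D$ can be varied freely. Let $\gamma_q$ be the stable geodesic issuing from $q\in D$, and let $A(q)\in D$ be its position after one turn. The centre is an attracting fixed point of $A$. Let $Q$ be a function on $D$ that vanishes to order $2$ or $3$ at the centre. The geodesics $\gamma_q$ foliate a neighbourhood of a short arc of $c$ just after $D$, which we choose without multiple points. So there is a function $w$, supported near this arc, such that on the first passage and for $q$ near the centre,
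$$w(\gamma_q(t))=\kappa(t)\big(Q(q)-Q(A(q))\big),\qquad \int\kappa=1.$$

For the metrics $e^{2\varepsilon w}g$, the geodesic $c$ and the distance term in (\ref{f}) are unchanged, and $B$ depends smoothly on $\varepsilon$. Now $B(q)$ is the asymptotic excess of the length of $\gamma_q$ over that of $c$. Since $\gamma_q$ approaches $c$ exponentially fast and $w$ vanishes on $c$, the first variation formula gives
\begin{equation}\label{variation}
\partial_\varepsilon B(q)\big|_{\varepsilon=0}=\int_0^\infty w(\gamma_q(t))\,dt=\sum_{i\geq0}\big(Q(A^iq)-Q(A^{i+1}q)\big)=Q(q).
\end{equation}

Shrink $\U$ so that the total multiplicity over one period is constant. Choose $g\in\U$ with the largest number of singular times. Near $g$, each singular time $t_0$ then moves continuously and keeps its multiplicity. We claim that this multiplicity is one.

Let $H(\tau,\varepsilon)$ be the Hessian of $d(c(\tau),\cdot)+B$ at the centre of $D$, and let $N$ be the kernel of $H(t_0,0)$. The form $\partial_\tau H$ is positive definite, by the Riccati equation. The singular time $\tau=\tau(\varepsilon)$ has multiplicity $\dim N$, so the Schur complement of $H(\tau,\varepsilon)$ on $N$ vanishes. By (\ref{variation}),
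$$(\tau-t_0)\,\partial_\tau H|_N+\varepsilon\Hess Q|_N=O\big((\tau-t_0)^2+\varepsilon^2\big).$$
Hence $\Hess Q|_N$ is a multiple of $\partial_\tau H|_N$. As $\Hess Q$ is arbitrary, $\dim N=1$.

Now take $Q$ cubic and nonzero on $N$. The Hessian does not change, and by (\ref{variation}) the third derivative along $N$ is nonzero for small $\varepsilon\neq0$. Being a fold is an open condition, so we can treat the finitely many singular times one after another.
\end{proof}

\begin{lem}\label{ends}
Let $g\in\D$, with its family $(\sigma_m)$. The times $t_x$ and $t_y$ are regular for both $c^+$ and $c^-$, and $\sigma_m$ is nondegenerate for large $|m|$.
\end{lem}

\begin{proof}
We first prove the following alternative.
\begin{itemize}
\item If $t_x$ is regular for $c^+$ and $t_y$ is regular for $c^-$, then $\sigma_m$ is nondegenerate for all large positive $m$.
\item Otherwise, $\sigma_m$ is invisible for all large positive $m$.
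\end{itemize}

In the first case, the space of Jacobi fields vanishing at $t_x$ is transverse to the stable space. Its iterates under the linearized Poincar\'e map $P$ tend to the unstable space, which contains no nonzero field vanishing at $t_y$. This gives the assertion.

In the second case, take $D,B,f$ as in (\ref{f}) for $(c^+,t_x)$, and $D',B',f'$ for $(c^-,t_y)$. We apply the inclination lemma \cite{PM} to the fibres over $q\in D$ and $q'\in D'$. If the discs are small and $m$ is large, there is a unique geodesic from $q$ to $q'$ close to the corresponding part of $\sigma_m$. It is nondegenerate, and its end velocities tend uniformly to $-\nabla B(q)$ and $\nabla B'(q')$. Let $S_m(q,q')$ be its length. Up to additive constants, the functions
$$F_m(q,q')=d(x,q)+S_m(q,q')+d(q',y)$$
converge in $C^1$ to $F(q,q')=f(q)+f'(q')$.

Critical points of $F_m$ are long geodesics from $x$ to $y$. By $(*)$, such geodesics have finitely many initial and final directions. So, for small discs chosen independently of $m$, the centre is the only critical point of $F_m$. Its local homology is that of $\sigma_m$, up to a shift of degrees. To see this, use broken geodesics with vertices on transverse discs, and eliminate the vertices between $D$ and $D'$ by the Morse lemma with parameters.

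By Lemma \ref{fold}, the centre is an isolated critical point of $F$, and in suitable coordinates $F$ is $u^3$ plus a function of the other variables. So $F+\varepsilon u$ has no critical point for $\varepsilon>0$. The homology of a Gromoll--Meyer pair is invariant under $C^1$-small perturbations \cite{Ch}. It therefore vanishes for $F$, and then for $F_m$ with $m$ large. This proves the alternative. The same alternative holds for negative $m$, with $c^+$ and $c^-$ exchanged.

Orient $c$ so that infinitely many $\sigma_m$ with $m>0$ are visible. We are then in the first case. Let $\Delta(m)$ be the determinant of the map that sends a normal Jacobi field vanishing at $t_x$ to its value at $t_y+mL$. It is nonzero for large positive $m$. It is also a matrix coefficient of $(\bigwedge^{n-1}P)^m$, so it satisfies a linear recurrence on $\Z$, and cannot vanish for all large negative $m$. Hence infinitely many $\sigma_m$ with $m<0$ are nondegenerate, and thus visible. So the first case holds in the negative direction too.
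\end{proof}

\subsection{The window}

A \emph{connection} is an orbit of the geodesic flow, other than $c^\pm$, that lies in $W^u(c^a)\cap W^s(c^b)$ for some signs $a,b$.

\begin{lem}\label{window}
Some metric in $\U$ has a connection.
\end{lem}

\begin{proof}
For $n=2$, Contreras and Oliveira \cite{CO} proved that every hyperbolic closed geodesic of a Kupka--Smale metric on a closed surface has a homoclinic orbit, and these metrics are dense \cite{CP}. So let $n\geq3$, and suppose that no metric in $\U$ has a connection. We shall split the homology of the loop space into two halves exchanged by reversal.

\medskip
\noindent\emph{Step 1: the Betti numbers.} The $c_i$ are simple and disjoint. So, for $g\in\D$, all long geodesics from $x$ to $y$ belong to the single family $(\sigma_m)$. By Lemma \ref{ends} and (\ref{index}), the numbers $\dim H_j(\Omega)$ are bounded. McCleary \cite{Mc} proved that the loop space of a simply connected finite complex has unbounded mod $2$ Betti numbers whenever the mod $2$ cohomology ring of the complex needs at least two generators. Hence $H^*(\widetilde M)=(\Z/2)[u]/(u^{r+1})$, with $u$ of some degree $e\geq2$ and $r\geq1$. The Eilenberg--Moore spectral sequence bounds the Poincar\'e series of $\Omega$ by
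$$\frac{1+t^{e-1}}{1-t^{e(r+1)-2}},$$
whose coefficients are $0$ or $1$. Thus $H_j(\Omega)=\Z/2$ for infinitely many $j$.

\medskip
\noindent\emph{Step 2: the levels.} For $g\in\D$, a geodesic from $x$ to $y$ that is visible in degree $j$ has $\ell=\mu j+O(1)$, by (\ref{index}) and (\ref{resonance}). The bound is uniform if $\U$ is small; it covers the geodesics of length at most $T$, whose indices are bounded. So there is a constant $C_0$ with the following property for this pair. The map $H_j(\Omega^a)\to H_j(\Omega)$ is an isomorphism for $a\geq\mu j+C_0$, and $H_j(\Omega^a)=H_{j-1}(\Omega^a)=0$ for $a\leq\mu j-C_0$.

From now on, let $\Omega$ be the space of contractible loops at a fixed point. Changing the endpoints shifts levels by a bounded amount. So there is a constant $C$ such that, for every $j\geq2$ and $b=\mu(g)j$:
\begin{itemize}
\item[(i)] $H_j(\Omega^{b+C})\to H_j(\Omega)$ is onto, and its kernel maps to zero in $H_j(\Omega^{b+2C})$;
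\item[(ii)] $H_{j-1}(\Omega^{b-2C})\to H_{j-1}(\Omega^{b-C})$ and $H_j(\Omega^{b-C})\to H_j(\Omega)$ are zero.
\end{itemize}
With a slightly larger $C$, this holds for \emph{every} $g\in\U$. Indeed, for fixed $j$, we can approximate $g$ by a metric of $\D$ so closely that $b$, and $\ell$ on the sublevel sets involved, change by less than $1$.

\medskip
\noindent\emph{Step 3: a family of functionals.} Fix $g\in\U$. Let $\rho\geq0$ be a smooth function that vanishes exactly on $c$, and to infinite order there. Take it so small that $g_s=e^{2s\rho}g$ lies in $\U$ for $0\leq s\leq1$. By (\ref{resonance}), all the $g_s$ have the same $\mu$, hence the same $b=\mu j$. A subscript $s$ will refer to $g_s$.

Choose a $1$-form $\eta$ on $M$ with $\eta(\dot c)=1$, and put $I(\gamma)=\int_\gamma\eta$. Choose a smooth even function $\chi:\R\to[0,1]$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $(-\frac12,\frac12)$. Set $K=4C+1$ and
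$$\Phi_\lambda=\ell_{1-\lambda}+\lambda K\chi(I/b)-\lambda\qquad(0\leq\lambda\leq1).$$
We claim that, for large $j$,
\begin{equation}\label{claim}
\partial_\lambda\Phi_\lambda<0\quad\text{at every critical point of $\Phi_\lambda$ on the level }b+2C .
\end{equation}
As in Struwe's monotonicity method \cite{St}, the derivative with respect to the parameter will provide compactness.

Let $\gamma$ be such a critical point and let $s=1-\lambda$. Its Euler--Lagrange equation is that of a $g_s$-geodesic, with a magnetic term proportional to $d\eta$. So $\gamma$ has constant speed, length $b+O(1)$ and geodesic curvature $O(1/b)$. Moreover
$$\partial_\lambda\Phi_\lambda(\gamma)=-\frac1{\ell_s(\gamma)}\int_0^1\rho(\gamma)\,|\dot\gamma|_s^2+K\chi(I(\gamma)/b)-1 .$$
Suppose that (\ref{claim}) fails for arbitrarily large $j$. Parametrize the offending curves $\gamma_j$ by arc length. Then
$$\int\rho(\gamma_j(t))\,dt\leq2K,\qquad |I(\gamma_j)|<b/2 .$$

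Let $N_\pm\subset TM$ be open neighbourhoods of $c^\pm$ on which $|\eta\mp1|<\frac1{10}$. By compactness, there is $\delta>0$ such that the integral of $\rho$ exceeds $\delta$ on every $g_s$-geodesic of length one whose initial unit vector lies outside $N_+\cup N_-$. The same is true for curves of small curvature. Hence $\dot\gamma_j$ spends a bounded time outside $N_+\cup N_-$.

Since $|I(\gamma_j)|<b/2$, it then spends time at least $b/10$ in each of $N_+$ and $N_-$, for large $j$. So there is a time $t_j$, at distance at least $b/30$ from both ends, at which $\dot\gamma_j$ lies in neither. A subsequence of $\gamma_j(t_j+\cdot)$ converges to a complete geodesic of some $g_s$. This geodesic is not contained in $c$, and $\rho$ has finite integral along it. Its limit sets therefore lie in $c^+\cup c^-$. By hyperbolicity it is a connection, contrary to our assumption. This proves (\ref{claim}).

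The differential of $I$ is a compact perturbation of that of the energy. So the family $\Phi_\lambda$ satisfies the Palais--Smale condition, with $\lambda$ allowed to vary. As $\partial_\lambda\Phi_\lambda\leq K$, it follows from (\ref{claim}) that, for a large constant $\Lambda$,
$$\partial_\lambda\Phi_\lambda-\Lambda\|\nabla\Phi_\lambda\|^2<0\quad\text{wherever }\Phi_\lambda=b+2C .$$
Here gradients are taken in the complete $H^1$ metric defined by $g$. The solutions of $d\gamma/d\lambda=-\Lambda\nabla\Phi_\lambda(\gamma)$ that start below this level thus stay below it. They have bounded speed, so they exist up to $\lambda=1$. We obtain a map
$$\Psi:\Omega_1^{b+2C}\longrightarrow V=\{\ell_0+K\chi(I/b)<b+2C+1\}.$$
It is homotopic in $\Omega$ to the inclusion. Since $I$ is odd under the reversal $\iota$ of loops and $\chi$ is even, $\Psi$ commutes with $\iota$.

\medskip
\noindent\emph{Step 4: parity.} The open sets $V_\pm=V\cap\{\pm I>-b/4\}$ cover $V$ and are exchanged by $\iota$. By the choice of $K$, we have $V_+\cap V_-\subset\Omega_0^{b-2C}$.

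Subdivide a $j$-cycle of $V$ as $z=z_++z_-$, with $z_\pm$ in $V_\pm$. The cycle $\partial z_+=\partial z_-$ lies in $V_+\cap V_-$, so by (ii) it bounds a chain $z_0$ in $\Omega_0^{b-C}$. Put
$$\pi_\pm[z]=[z_\pm+z_0]\in H_j(\Omega).$$
Other choices change $z_\pm+z_0$ by boundaries and by cycles of $\Omega_0^{b-C}$, which are null in $\Omega$ by (ii). So the maps $\pi_\pm:H_j(V)\to H_j(\Omega)$ are well defined. Their sum is induced by the inclusion, and $\pi_-\iota_*=\iota_*\pi_+$.

Take a large $j$ with $H_j(\Omega)=\Z/2$. Then $\iota_*$ acts trivially on this group. By (i), its generator comes from a class $h\in H_j(\Omega_1^{b+C})$, and $\iota_*h=h$ in $H_j(\Omega_1^{b+2C})$. So $v=\Psi_*h$ is invariant under $\iota_*$, and the generator equals
$$\pi_+v+\pi_-v=\pi_+v+\iota_*\pi_+v=2\pi_+v=0 .$$
This contradiction proves the lemma.
\end{proof}

\subsection{The new geodesics}

Take a metric of $\U$ with a connection. We make the connection transverse by a standard local perturbation (compare \cite{CP}). The corresponding geodesic tends to $c$ at both ends. So it has a short arc that avoids $c$ and the rest of the geodesic, and on which no nonzero stable or unstable Jacobi field vanishes. Along this arc, these two families of fields are described by symmetric solutions $S$ and $U$ of the Riccati equation.

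Multiply the metric by $e^{2\varepsilon\rho}$, with $\rho=\kappa(t)|q|^2$ around this arc, as in Lemma \ref{hyperbolic}. The connection survives. At the end of the arc, $S$ is unchanged and $\partial_\varepsilon U$ is positive definite. So $U-S$ is invertible for small $\varepsilon\neq0$, which means that the connection is transverse. It then persists on an open subset of $\U$.

Hence some $g\in\D$ has a transverse connection, say from $c^a$ to $c^b$. Let $(x,y)$ be its pair. By Lemma \ref{ends}, $S_xM$ is transverse to $W^s(c^a)$ at a vector $v_0$ of $c^a$, and $S_yM$ is transverse to $W^u(c^b)$ at a vector of $c^b$.

Take an arbitrarily small disc around $v_0$ in $S_xM$. By the inclination lemma, its forward orbit accumulates in $C^1$ on $W^u(c^a)$. So it crosses $W^s(c^b)$ transversally near the connection. By the inclination lemma again, it then accumulates on $W^u(c^b)$, and so meets $S_yM$.

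We obtain arbitrarily long geodesics from $x$ to $y$ that wind along $c^a$, follow the connection, and wind along $c^b$. Their initial vectors are different from $v_0$ but arbitrarily close to it. This contradicts $(*)$, which allows only finitely many initial vectors.

So every $\E_T$ is nowhere dense. For $g$ in the residual set $\G_0\setminus\bigcup_T\E_T$, each pair is joined by infinitely many rays, of which $k$ other points can meet at most $18k$. Therefore {\bf a generic metric on $M$ is totally insecure}.

\section{Conclusion}

The proof gives somewhat more than the absence of blocking sets.

\begin{thm}
Let $M$ be a closed connected manifold of dimension at least two. For a $C^\infty$-residual set of metrics, the following holds for all $x,y\in M$:
\begin{itemize}
\item infinitely many geodesic segments join $x$ to $y$ without meeting $x$ or $y$ in between;
\item no point other than $x$ and $y$ lies on more than $18$ of these unoriented segments.
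\end{itemize}
\end{thm}

\begin{cor}
On every closed connected manifold of dimension at least two, the totally insecure metrics are residual, hence dense, in the $C^\infty$ topology.
\end{cor}

The first assertion of the theorem says that, generically, Serre's theorem holds with geometrically distinct geodesics for every pair of points, including the pairs that lie on a closed geodesic. Our argument does not show that the totally insecure metrics contain an open dense set, as they do on the two-torus \cite{BaG}.

\end{document}
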